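\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\DeclareMathOperator{\diver}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ddr}{\frac{\mathrm d}{\mathrm dr}}
\newcommand{\av}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}

\begin{document}

\title{The Aronson-B\'enilan Estimate for the Full Hessian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The estimate of Aronson and B\'enilan bounds the Laplacian of the pressure in the porous medium equation from below. In two or more dimensions the corresponding bound on the Hessian matrix is false, and it has remained open whether the velocity has bounded variation. We prove that every non-negative solution in the whole space satisfies the pointwise inequality $|D^2p|\le C(\Delta p+c/t)$, in any dimension and for any exponent in the slow diffusion range. As a consequence, the velocity is locally a special function of bounded variation at every positive time. The proof rests on integrating the equation for $\Delta p$ against a suitable weight.
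\end{abstract}

\maketitle

\section{Introduction}

The porous medium equation (PME) describes a density, $n(t,x)\geq0$, which is transported with the velocity $-\nabla p$ given by Darcy's law, the pressure being a power of the density:
\begin{equation}\label{eq:pme}
\partial_t n-\diver(n\nabla p)=0,\qquad p=n^\gamma,\qquad (t,x)\in(0,T)\times\R^N .
\end{equation}
Here $\gamma>0$, so that the usual exponent is $m=\gamma+1>1$. By a \emph{solution} we mean a continuous, non-negative solution in the sense of distributions, and we refer to \cite{Vaz07} for the general theory. Where it is positive, the pressure is smooth and satisfies
\begin{equation}\label{eq:p}
\partial_t p=\gamma p\,w+|\nabla p|^2,\qquad w:=\Delta p .
\end{equation}
Its gradient jumps across a moving free boundary. The best one can hope for is therefore that the Hessian, $H:=D^2p$, is a measure.

For the trace of the Hessian this has been known since 1979. Aronson and B\'enilan \cite{AB79} applied the maximum principle to the equation
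\begin{equation}\label{eq:w}
\partial_t w=\gamma p\,\Delta w+2(\gamma+1)\nabla p\cdot\nabla w+\gamma w^2+2|H|^2,
\end{equation}
where $|H|$ is the Frobenius norm, and obtained the \emph{AB-estimate}
\begin{equation}\label{eq:AB}
\Delta p\geq-\frac kt,\qquad k:=\frac{N}{N\gamma+2}.
\end{equation}
Thus $\Delta p(t)$ is a Radon measure, which answers the question when $N=1$. It does not do so when $N\ge2$, since the Calder\'on-Zygmund inequality fails in $L^1$, cf. \cite{Orn62}.

For the heat equation, the analogue of Eq.~\eqref{eq:AB} is the inequality of Li and Yau \cite{LY86}, and Hamilton \cite{Ham93} showed that it is the trace of a lower bound on the whole Hessian. His argument does not carry over to the PME, because of the last term in
\[
\partial_tH=\gamma p\,\Delta H+2\nabla p\cdot\nabla H+\gamma wH+2H^2+\gamma\,(\nabla p\otimes\nabla w+\nabla w\otimes\nabla p).
\]
In fact the conclusion is false. When a hole in the support closes, the pressure may behave like $|x|^\alpha$ with $0<\alpha<1$, cf. \cite{AG93,AA95}, and then the smallest eigenvalue of $H$ is not bounded from below.

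In this paper we show that the Laplacian nevertheless controls the whole Hessian, point by point. Every solution satisfies
\begin{equation}\label{eq:main}
|D^2p|\le C(N,\gamma)\Big(\Delta p+\frac{2k}{t}\Big)
\end{equation}
at every time $t\in(0,T)$, classically in $\{p>0\}$ and in the sense of measures in $\R^N$. In particular, $\nabla p(t)\in BV_{\rm loc}(\R^N)$. No assumption is made on the initial data or on the free boundary.

\subsection{Second Derivatives in the Regularity Theory}

Caffarelli and Friedman \cite{CF80} deduced from the AB-estimate that solutions and their free boundaries are H\"older continuous. For compactly supported data the pressure becomes Lipschitz continuous after some time, \cite{CVW87}, and Kienzler, Koch and V\'azquez \cite{KKV18} proved that it is smooth up to the free boundary for large times, as well as near points where it is close to a travelling wave. These results leave aside the intermediate times, at which fronts collide and holes close. For recent work on the free boundary and on convexity we refer to \cite{LWZ26} and \cite{Yu26}.

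Less is known for arbitrary solutions. The optimal regularity in fractional Sobolev spaces obtained in \cite{Ges21,GST20} involves fewer than two derivatives. The estimate closest to ours is
\[
\iint p\,|D^2p|^2\dd x\dd t\le C,
\]
see David and Perthame \cite{DP21}, and \cite{AlB20} for related inequalities. It is integrated in time, and its weight vanishes too fast at the free boundary to give $D^2p\in L^1(\{p>0\})$ by the Cauchy-Schwarz inequality, since $1/p$ is not integrable there even for a travelling wave. The extensions of Eq.~\eqref{eq:AB} to manifolds, \cite{LNVV09}, and to discrete schemes, \cite{Cou26,DFM26}, bound a scalar quantity from one side.

Whether $\nabla p$ has bounded variation also matters for transport, as $BV$ is the regularity required in Ambrosio's theory \cite{Amb04}. The construction of Lagrangian flows for the PME by Jacobs \cite{Jac22} starts from the premise that this regularity is not available. We know of no earlier proof or counterexample for general solutions in dimension $N\ge2$, even after integration in time.

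\subsection{Weighted Estimates}

Our starting point is the approach of Bevilacqua, Perthame and Schmidtchen \cite{BPS20}, which builds on \cite{GPS19,DP21}. They multiply the inequality for $w$ by a weight $h$ and integrate it. The weight is chosen so that the terms without a sign cancel, and the quadratic term then provides dissipation. In \cite{BPS20} the weight is a function of $p$ that solves an ordinary differential equation, and $|H|^2$ is replaced by its lower bound $w^2/N$.

We keep the term $|H|^2$, and we let the weight solve the adjoint of Eq.~\eqref{eq:w}, starting from a Dirac mass at the point where $H$ is to be estimated. Such weights were used for Hamilton-Jacobi equations by Evans \cite{Eva10}. We also add to the adjoint equation a drift in the direction of $-\nabla w$. This produces a second dissipation term, which is \emph{linear} in $|\nabla w|$. A similar modification of the Poisson kernel appears in the work of Bourgain \cite{Bou93} and of Mozolyako and Havin \cite{MH17} on the variation of positive harmonic functions.

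We then read Eq.~\eqref{eq:p} as a Hamilton-Jacobi equation with source $\gamma pw$. The two dissipation terms are exactly those needed to show that averages of $H$ change little along a backward characteristic. If $|H|$ were much larger than $w+2k/t$ at some point, it would therefore have been large for some time, and this would contradict the bound on the dissipation.

\subsection{Plan of the paper}

In Section~\ref{sec:L2} we construct the weight, bound it from below, and obtain an $L^2$-estimate of the Hessian on a family of moving balls. In Section~\ref{sec:Linf} we deduce the pointwise estimate \eqref{eq:main}. Section~\ref{sec:L1} contains the resulting $L^1$-estimates, at a fixed time and along particle trajectories. We close with some comments in Section~\ref{sec:concl}. Throughout, $c$ and $C$ denote positive constants that depend only on $N$ and $\gamma$.

\section{$L^2$-type estimate}\label{sec:L2}

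We call a solution \emph{regular} if $p$ is smooth on $[0,T]\times\R^N$, bounded together with all its derivatives, and $\inf p>0$. In this section $p$ is regular. We set
\[
b:=w+\frac{2k}{t},
\]
so that $b\ge k/t$ by Eq.~\eqref{eq:AB}. Since $H$ is bounded, there is a number $\Lambda\ge1$, which for now depends on the solution, such that
\begin{equation}\label{eq:Lambda}|H|\le\Lambda\, b\qquad\text{in }(0,T]\times\R^N .
\end{equation}
We fix a point $(t_0,x_0)\in(0,T]\times\R^N$ and write
\[
p_0:=p(t_0,x_0),\qquad \xi:=\nabla p(t_0,x_0),\qquad b_0:=b(t_0,x_0),\qquad M:=\Lambda b_0 .
\]
Note that
\begin{equation}\label{eq:order}
M\ge b_0\ge k/t_0 .
\end{equation}
We translate so that $x_0=0$, and we regard all functions as functions of $(r,x)$, where $r:=t_0-t\in[0,t_0/2]$ is the backward time. The affine solution of Eq.~\eqref{eq:p} with the same value and gradient as $p$ at $(0,0)$, and the corresponding error, are
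\[
a(r,x):=p_0+\xi\cdot x-r|\xi|^2,\qquad g:=p-a .
\]
Finally, we define
\[
s(r):=p_0+r|\xi|^2,\qquad \ell(r):=\sqrt{r\,s(r)},\qquad \cB_r:=\big\{x:\ |x-2r\xi|<\ell(r)/2\big\}.
\]
Thus $s(r)$ is the value of $a$ on the characteristic $x=2r\xi$, and $\ell(r)$ is the associated diffusion length. The aim of this section is the following result.

\begin{theorem}[$L^2$-theory on moving balls]\label{th:L2}
There are constants $\e\in(0,k/4]$ and $C$, depending only on $N$ and $\gamma$, such that for $0<r\le\e/M$
\begin{equation}\label{eq:tube}
\sup_{\cB_r}p\le 2s(r),\qquad \sup_{\cB_r}|\nabla g|\le\frac{\ell(r)}{r},\qquad \fint_{\cB_r}|H|\dd x\le CM,
\end{equation}
and such that
\begin{equation}\label{eq:diss}
\int_0^{\e/M}\fint_{\cB_r}\Big(|H|^2+\frac{\ell(r)}{r}\,|\nabla w|\Big)\dd x\dd r\le C\,b_0 .
\end{equation}
\end{theorem}

The essential point is that the right-hand side of Eq.~\eqref{eq:diss} involves $b_0$ and not $M$. We first prove the estimate with a weight, and then show that the weight is bounded from below on $\cB_r$.

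\subsection{$L^2$-estimates with a weight}

We say that a vector field $\beta$ on $[0,t_0/2]\times\R^N$ is \emph{admissible} if it is smooth, bounded together with all its derivatives, and
\begin{equation}\label{eq:beta}
|\beta(r,x)|\le\frac{\ell(r)}{4r},\qquad \beta\cdot\nabla w\le0 .
\end{equation}
The associated weight $h$ is the fundamental solution of
\begin{equation}\label{eq:h}
\partial_rh=\gamma\Delta(ph)-\diver\big((2(\gamma+1)\nabla p+\beta)\,h\big),\qquad h(0,\cdot)=\delta_0 .
\end{equation}
This equation is uniformly parabolic with smooth coefficients. For $r>0$, $h(r,\cdot)$ is a smooth probability density, namely that of the diffusion process
\[
\mathrm dX_r=\big(2(\gamma+1)\nabla p+\beta\big)\dd r+\sqrt{2\gamma p}\dd W_r,\qquad X_0=0,
\]
where $W$ is a Brownian motion in $\R^N$ and the coefficients are evaluated at $(r,X_r)$. For a smooth function $f$ with bounded derivatives, It\^o's formula reads
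\begin{equation}\label{eq:ito}
\begin{gathered}
\mathrm df(r,X_r)=\cL f\dd r+\sqrt{2\gamma p}\,\nabla f\cdot\mathrm dW_r,\\
\cL:=\partial_r+\gamma p\Delta+\big(2(\gamma+1)\nabla p+\beta\big)\cdot\nabla .
\end{gathered}
\end{equation}
Since $\partial_r=-\partial_t$, Eqs.~\eqref{eq:p} and \eqref{eq:w} give
\begin{align}
\cL w&=-\gamma w^2-2|H|^2+\beta\cdot\nabla w,\label{eq:Lw}\\
\cL \nabla g&=-\gamma w\nabla p+2\gamma H\nabla p+H\beta,\label{eq:LDg}\\
\cL p&=(2\gamma+1)|\nabla p|^2+\beta\cdot\nabla p,\label{eq:Lp}\\
\cL g&=\big((2\gamma+1)\nabla p-\xi+\beta\big)\cdot\nabla g.\label{eq:Lg}
\end{align}

\begin{lemma}\label{lem:weighted}
For every admissible $\beta$ and every $r\in(0,t_0/2]$,
\[
\int_0^{t_0/2}\!\int_{\R^N}h\,\big(2|H|^2-\beta\cdot\nabla w\big)\dd x\dd \rho\le b_0,\qquad\text{and}\qquad \int_{\R^N}h\,|H|\,(r,x)\dd x\le 3M .
\]
\end{lemma}

\begin{proof}
Integrating Eq.~\eqref{eq:Lw} against $h$, we find
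\[
\int_{\R^N}hw\,(r,x)\dd x+\int_0^r\!\int_{\R^N}h\,\big(\gamma w^2+2|H|^2-\beta\cdot\nabla w\big)\dd x\dd\rho=w(0,0)=b_0-\frac{2k}{t_0}.
\]
As $t\ge t_0/2$, the AB-estimate gives $w\ge-2k/t_0$, and the first inequality follows. The double integral is non-negative and $b\le w+4k/t_0$. Hence $\int hb\dd x\le b_0+2k/t_0\le3b_0$, by Eq.~\eqref{eq:order}. The second inequality now follows from Eq.~\eqref{eq:Lambda}.
\end{proof}

\subsection{Lower bound on the weight}

We begin with a change of scale. Given $\rho>0$, we replace $p$, $\beta$ and $h$ by
\[
\frac{1}{s(\rho)}\,p\big(\rho r,\ell(\rho)x\big),\qquad \frac{\rho}{\ell(\rho)}\,\beta\big(\rho r,\ell(\rho)x\big),\qquad \ell(\rho)^N h\big(\rho r,\ell(\rho)x\big).
\]
Because $\ell(\rho)^2=\rho\,s(\rho)$, these are again a regular solution, an admissible field and its weight. The quantities $H$, $b_0$ and $M$ are multiplied by $\rho$, the time $t_0$ is divided by $\rho$, and $\Lambda$ is unchanged. The time $r=\rho$ becomes $r=1$, and $s(1)=\ell(1)=1$. If $\rho M\le\min(1,k/4)$, we are thus reduced to the \emph{normalised} situation
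\begin{equation}\label{eq:norm}
p_0+|\xi|^2=1,\qquad M\le\min(1,k/4).
\end{equation}
In this situation $t_0\ge4$, by Eq.~\eqref{eq:order}. Everything is therefore defined for $0\le r\le2$, and on this interval
\begin{equation}\label{eq:betanorm}
|\beta|\le\frac14\Big(\sqrt{\frac{p_0}{r}}+|\xi|\Big)\le r^{-1/2}.
\end{equation}

The next lemma says that, for small $M$, the weight lives where $p$ is close to $a$, and that a fixed part of it stays away from the vacuum.

\begin{lemma}\label{lem:conc}
Assume Eq.~\eqref{eq:norm} and let $\beta$ be admissible. Then
\begin{equation}\label{eq:close}
\int_{\R^N}h\,\min(|g|,1)\,(r,x)\dd x\le CM^{1/4},\qquad 0<r\le2 .
\end{equation}
Moreover, there are $\e_0,c_0,R>0$, depending only on $N$ and $\gamma$, such that for $M\le\e_0$
\begin{equation}\label{eq:mass}
\int_{\{|x|\le R,\ p(1/2,x)\ge1/8\}}h(1/2,x)\dd x\ge c_0 .
\end{equation}
\end{lemma}

\begin{proof}
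Both $g$ and $\nabla g$ vanish at $(0,0)$. Let $\tau$ be the first time $r\le2$ at which $(|g|+|\nabla g|)(r,X_r)=1$, with $\tau=2$ if there is none. We write
\[
f^*:=\sup_{r\le\tau}|f(r,X_r)|,\qquad Y:=2+\sup_{r\le\tau}|X_r| .
\]
Along the path and up to time $\tau$ we have $|\nabla p|\le2$ and $p\le a+1\le Y$. We shall use the Burkholder-Davis-Gundy inequality, \cite{KS91}: for a continuous martingale starting from zero and $q=1,2$, the $q$-th moment of its supremum is bounded by a constant times the moment of order $q/2$ of its quadratic variation.

By Eq.~\eqref{eq:betanorm}, the drift of $X$ contributes at most $C$ up to time $\tau$. The quadratic variation is at most $CY$. Hence $\E Y^2\le C+C\,\E Y$, and both sides are finite because the coefficients are bounded. It follows that
\begin{equation}\label{eq:Y}
\E Y^2\le C .
\end{equation}

Next we apply Eq.~\eqref{eq:ito} to $\nabla g$. By Eq.~\eqref{eq:LDg}, $|\cL\nabla g|\le Cr^{-1/2}|H|$ up to time $\tau$. Using the Cauchy-Schwarz inequality and Lemma~\ref{lem:weighted}, we obtain
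\begin{align*}
\E(\nabla g)^*&\le C\int_0^2r^{-1/2}\,\E|H(r,X_r)|\dd r+C\,\E\Big(Y\int_0^2|H(r,X_r)|^2\dd r\Big)^{1/2}\\
&\le CM+Cb_0^{1/2}\le CM^{1/2}.
\end{align*}
Similarly, Eq.~\eqref{eq:Lg} gives $|\cL g|\le Cr^{-1/2}|\nabla g|$ up to time $\tau$. Since $(\nabla g)^*\le1$,
\[
\E g^*\le C\,\E\big[Y^{1/2}(\nabla g)^*\big]\le C\big(\E(\nabla g)^*\big)^{1/2}\le CM^{1/4}.
\]
On the event $\{\tau<2\}$ we have $g^*+(\nabla g)^*\ge1$, and so
\begin{equation}\label{eq:tau}
\Prob(\tau<2)\le CM^{1/4}.
\end{equation}
The left-hand side of Eq.~\eqref{eq:close} is at most $\E g^*+\Prob(\tau<2)$, which proves the first statement.

For the second one, let $\tau':=\min(\tau,1/2)$ and $Z:=p(\tau',X_{\tau'})$. By Eq.~\eqref{eq:Lp}, up to time $\tau$,
\[
\cL p\ge|\xi|^2-|\xi||\beta|-Cr^{-1/2}|\nabla g| .
\]
By Eq.~\eqref{eq:betanorm},
\[
\int_0^r|\xi||\beta|\dd\rho\le\frac14\big(2|\xi|\sqrt{p_0r}+r|\xi|^2\big)\le\frac{s(r)}{2}.
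\]
Together with Eq.~\eqref{eq:tau} and $s(1/2)\geq1/2$, this yields
\[
\E Z\ge\frac{s(1/2)}{2}-CM^{1/4}\ge\frac15,
\]
provided that $M$ is small enough. On the other hand $Z\le Y$, so that
\[
\E Z\le\frac18+(\E Y^2)^{1/2}\,\Prob(Z\ge1/8)^{1/2}.
\]
In view of Eq.~\eqref{eq:Y}, we deduce $\Prob(Z\ge1/8)\ge3c_0$ for some $c_0=c_0(N,\gamma)>0$. We choose $R$ large and $\e_0$ small, so that the events $\{Y>R\}$ and $\{\tau<2\}$ each have probability at most $c_0$. Outside these events $|X_{1/2}|\le R$ and $Z=p(1/2,X_{1/2})$, and Eq.~\eqref{eq:mass} follows.
\end{proof}

To turn this into a pointwise bound we use two classical results.
\begin{itemize}
\item[(A)] Solutions of the PME that are locally uniformly bounded on an open set are equicontinuous on its compact subsets, \cite{DF85}. Where they are also locally uniformly positive, all their derivatives are locally uniformly bounded, \cite{LSU68}.
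\item[(B)] Let $h\ge0$ solve $\partial_rh=\diver(\sigma\nabla h+Vh)$ in a cylinder (an interval times a ball), with $L^{-1}\le\sigma\le L$ and $|V|\le L$. Then the supremum of $h$ on a compact subcylinder is at most a constant times its infimum on any strictly later one. Moreover, the H\"older norm of $h$ on a compact subcylinder is at most a constant times $\sup h$. The constants and the H\"older exponent depend only on $N$, $L$ and the cylinders, \cite{AS67}.
\end{itemize}

\begin{lemma}\label{lem:lower}
There are $\e\in(0,k/4]$ and $c>0$, depending only on $N$ and $\gamma$, such that for every admissible $\beta$ and $0<r\le\e/M$,
\[
h\ge c\,\ell(r)^{-N},\qquad p\le2s(r),\qquad |\nabla g|\le\frac{\ell(r)}r\qquad\text{on }\{r\}\times\cB_r .
\]
\end{lemma}

\begin{proof}
By scaling, it suffices to treat $r=1$ in the normalised situation with $M\le\e$. We argue by contradiction. Then there is a sequence of normalised solutions $p_j$, with admissible fields $\beta_j$ and weights $h_j$, such that $M_j\to0$ and at least one of the inequalities
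\begin{equation}\label{eq:fail}
h_j\ge1/j,\qquad p_j\le2,\qquad|\nabla p_j-\xi_j|\le1
\end{equation}
fails at some point $(1,x)$ with $|x-2\xi_j|<1/2$. Passing to a subsequence, the affine functions $a_j$ converge to $a=p_0+\xi\cdot x-r|\xi|^2$, where $p_0\ge0$ and $p_0+|\xi|^2=1$.

\emph{1. Compactness of the pressures.} For $r\le2$ we have $t\ge2$, hence $\gamma w_j\ge-\gamma k/2\ge-1/2$. By Eq.~\eqref{eq:p}, $\partial_rp_j\le p_j/2-|\nabla p_j|^2$. Along the segment from $(0,0)$ to $(r,x)$ this gives
\[
\frac{\mathrm d}{\mathrm d\rho}\,p_j\Big(\rho,\frac{\rho x}{r}\Big)\le\frac{p_j}2+\frac{|x|^2}{4r^2},\qquad\text{and therefore}\qquad p_j(r,x)\le3\Big(1+\frac{|x|^2}{4r}\Big).
\]
By (A), a subsequence of $p_j$ converges locally uniformly in $(0,2)\times\R^N$ to a continuous function $p_\infty$. The convergence is locally smooth in the open set $\Omega:=\{p_\infty>0\}$.

\emph{2. Compactness of the weights.} Eq.~\eqref{eq:h} can be written as
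\[
\partial_rh_j=\diver\big(\gamma p_j\nabla h_j-((\gamma+2)\nabla p_j+\beta_j)h_j\big).
\]
Thus (B) applies on every cylinder compactly contained in $\Omega$, uniformly for large $j$. Since $\int h_j\dd x=1$ at each time, the Harnack inequality shows that the $h_j$ are locally uniformly bounded in $\Omega$. They are therefore locally equicontinuous, and a subsequence converges locally uniformly in $\Omega$ to a function $h_\infty\ge0$. It has the following properties.
\begin{itemize}
\item[(i)] We have $p_\infty=a$ at every point of $\Omega$ where $h_\infty>0$. This follows from Eq.~\eqref{eq:close}.
\item[(ii)] There is a point $(1/2,x_1)\in\Omega$ where $h_\infty>0$. Indeed, for large $j$, the domain of integration in Eq.~\eqref{eq:mass} is contained in the compact set $\{|x|\le R,\ p_\infty(1/2,x)\ge1/16\}$.
\item[(iii)] If $r$ increases strictly along a compact segment in $\Omega$, and $h_\infty>0$ at its initial point, then $h_\infty>0$ on the whole segment. This follows by covering the segment with small cylinders, as the Harnack inequality passes to the limit.
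\end{itemize}

\emph{3. Identification of the limit.} Let $|x_2-2\xi|\le3/4$. Then $a(1,x_2)=1+\xi\cdot(x_2-2\xi)$ lies in $[1/4,7/4]$. By (i) and (ii) we also have $a(1/2,x_1)>0$. Hence $a>0$ on the closed segment from $(1/2,x_1)$ to $(1,x_2)$.

Suppose that this segment leaves $\Omega$, and consider its first point outside $\Omega$. Before that point, $h_\infty>0$ by (iii), and so $p_\infty=a$ by (i). By continuity, $p_\infty=a>0$ at the point itself, which is absurd. The segment is therefore contained in $\Omega$, and $h_\infty>0$ and $p_\infty=a$ at $(1,x_2)$.

It follows that, on the compact set $\{1\}\times\{|x-2\xi|\le3/4\}$, the weights $h_j$ converge uniformly to a positive continuous function, while $p_j\to a\le7/4$ and $\nabla p_j\to\xi$ uniformly. All three inequalities in Eq.~\eqref{eq:fail} then hold there for large $j$, which is a contradiction.
\end{proof}

\subsection{$L^2$-estimates without a weight}

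\begin{proof}[Proof of Theorem~\ref{th:L2}]
Eq.~\eqref{eq:tube} follows from Lemmas~\ref{lem:weighted} and \ref{lem:lower} with $\beta=0$. To prove Eq.~\eqref{eq:diss}, let $\chi:[0,\infty)\to[0,1]$ be smooth, zero near the origin and equal to one on $[1,\infty)$. For $\delta>0$, the field
\[
\beta=-\frac{\ell(r)}{4r}\,\chi\Big(\frac r\delta\Big)\frac{\nabla w}{\sqrt{|\nabla w|^2+\delta}}
\]
is admissible. The same two lemmas give
\[
\int_0^{\e/M}\fint_{\cB_r}\Big(2|H|^2+\frac{\ell(r)}{4r}\,\chi\Big(\frac r\delta\Big)\frac{|\nabla w|^2}{\sqrt{|\nabla w|^2+\delta}}\Big)\dd x\dd r\le Cb_0,
\]
with $C$ independent of $\delta$. We let $\delta\to0$ and use Fatou's lemma.
\end{proof}

\section{$L^\infty$-type estimate}\label{sec:Linf}

We can now bound the ratio $|H|/b$ independently of the solution. This is our main result.

\begin{theorem}[Pointwise bound on $D^2p$]\label{th:main}
Let $N\ge1$ and $\gamma>0$. There is a constant $C_*=C_*(N,\gamma)$ such that, for every solution of Eq.~\eqref{eq:pme} and every $t\in(0,T)$, the distribution $D^2p(t)$ is a Radon measure on $\R^N$ and
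\begin{equation}\label{eq:thm}
|D^2p(t)|\le C_*\Big(\Delta p(t)+\frac{2k}{t}\Big)
\end{equation}
in the sense of measures. In particular, the inequality holds at every point where $p>0$.
\end{theorem}

By the AB-estimate, $2k$ may be replaced by any number larger than $k$, at the cost of a larger constant. The term in $1/t$ cannot be omitted, as the Barenblatt solutions show. The term $\Delta p$ cannot be omitted either, even for a bound from below only, because of the focusing solutions of \cite{AG93}.

\begin{remark}
The theorem is global in nature. For $N\ge2$, the function defined by $n^{\gamma+1}=1+x_1x_2$ is a stationary solution in the unit ball. At the origin it has $\Delta p=0$ and $D^2p\neq0$, so it violates Eq.~\eqref{eq:thm} for large $t$.
\end{remark}

\subsection{$L^\infty$-estimates for regular solutions}

Let $p$ be regular and let $\Lambda$ be the supremum of $|H|/b$ over $(0,T]\times\R^N$. We have to show that $\Lambda\le C$, so we may assume $\Lambda\ge1$. We choose $(t_0,x_0)$ such that
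\begin{equation}\label{eq:choice}
|H(t_0,x_0)|\ge\frac{\Lambda b_0}{2}=\frac M2,
\end{equation}
and we use the variables and the notation of Section~\ref{sec:L2}, with $0<r\le\e/M$.

Let $K\ge0$ be a smooth radial function with compact support in $\{|y|<1/2\}$ and with integral one. We consider the averages
\[
\av f(r):=\int_{\R^N}f\big(r,\,2r\xi+\ell(r)y\big)K(y)\dd y .
\]
They tend to $f(0,0)$ as $r\to0$, and they satisfy
\begin{equation}\label{eq:avg}
\ddr\av f=\av{(\partial_r+2\xi\cdot\nabla)f}+\ell'\int_{\R^N}(y\cdot\nabla f)\,K\dd y .
\end{equation}
Integration by parts gives
\begin{equation}\label{eq:ibp}
|\av{D^jf}|\le C\ell^{-j}\fint_{\cB_r}|f|\dd x,\qquad j=0,1,2 .
\end{equation}
From $\ell^2=rp_0+r^2|\xi|^2$ and from Eq.~\eqref{eq:p} we also have
\begin{equation}\label{eq:ell}
\frac s\ell=\frac\ell r,\qquad \frac{\ell}{2r}\le\ell'\le\frac\ell r,
\end{equation}
and
\begin{equation}\label{eq:g}
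(\partial_r+2\xi\cdot\nabla)g=-\gamma pw-|\nabla g|^2 .
\end{equation}

\medskip
\emph{1. The averaged gradient.} We apply Eq.~\eqref{eq:avg} to $\nabla g$. As $D^2g=H$, Eq.~\eqref{eq:g} gives
\[
\ddr\av{\nabla g}=-\gamma\av{\nabla(pw)}-2\av{H\nabla g}+\ell'\int_{\R^N}Hy\,K\dd y .
\]
By Eqs.~\eqref{eq:ibp}, \eqref{eq:tube} and \eqref{eq:ell}, the right-hand side is bounded by
\[
C\Big(\frac s\ell+\frac\ell r+\ell'\Big)\fint_{\cB_r}|H|\dd x\le CM\ell' .
\]
Since $\nabla g(0,0)=0$, we obtain $|\av{\nabla g}|\le CM\ell$. The Poincar\'e inequality on $\cB_r$ then yields
\begin{equation}\label{eq:grad}
\fint_{\cB_r}|\nabla g|^2\dd x\le C\ell^2\Big(\fint_{\cB_r}|H|^2\dd x+M^2\Big).
\end{equation}

\medskip
\emph{2. The averaged Hessian.} Next we apply Eq.~\eqref{eq:avg} to $H$. Writing $pw=p(w-\av w)+\av wp$, we get
\[
\ddr\av H=-\gamma\underbrace{\big\langle D^2\big(p(w-\av w)\big)\big\rangle}_{I_1}-\gamma\underbrace{\av w\av H}_{I_2}-\underbrace{\big\langle D^2|\nabla g|^2\big\rangle}_{I_3}+\ell'\underbrace{\int_{\R^N}(y\cdot\nabla H)\,K\dd y}_{I_4}.
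\]
For the first term we use Eq.~\eqref{eq:ibp}, the bound $p\le2s$ and the Poincar\'e inequality in $L^1$:
\[
|I_1|\le\frac{Cs}{\ell^2}\fint_{\cB_r}|w-\av w|\dd x\le C\,\frac\ell r\fint_{\cB_r}|\nabla w|\dd x .
\]
By Eqs.~\eqref{eq:tube}, \eqref{eq:ibp} and \eqref{eq:grad},
\[
|I_2|+|I_3|\le C\Big(\fint_{\cB_r}|H|^2\dd x+M^2\Big).
\]
The last term appears to contain all third derivatives of $p$, but it involves only $\nabla w$. Indeed, as $K$ is radial, $yK=-\nabla J$ for a smooth radial function $J$ with compact support in $\{|y|<1/2\}$. Using $\Delta H_{ij}=\partial_i\partial_jw$ and integrating by parts twice, we find
\[
(I_4)_{ij}=\ell\int_{\R^N}\Delta H_{ij}\,J\dd y=\ell\int_{\R^N}\partial_i\partial_jw\,J\dd y=\int_{\R^N}y_i\,\partial_jw\,K\dd y .
\]
Collecting the four terms, we arrive at
\[
\Big|\ddr\av H\Big|\le C\fint_{\cB_r}\Big(|H|^2+\frac\ell r|\nabla w|\Big)\dd x+CM^2 .
\]
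We integrate in $r$ and use Eq.~\eqref{eq:diss}. This gives a constant $C_1=C_1(N,\gamma)$ such that
\begin{equation}\label{eq:drift}
|\av H(r)-H(0,0)|\le C_1\big(b_0+M^2r\big),\qquad 0<r\le\e/M .
\end{equation}

\medskip
\emph{3. Closing the estimate.} If $\Lambda\le8C_1$ there is nothing to prove. Otherwise $C_1b_0\le M/8$. We set $\e_1:=\min(\e,1/(8C_1))$. By Eqs.~\eqref{eq:choice} and \eqref{eq:drift},
\[
|\av H(r)|\ge\frac M4\qquad\text{for }0<r\le\frac{\e_1}M .
\]
Using Eq.~\eqref{eq:diss} once more, we obtain
\[
\frac{\e_1M}{16}\le\int_0^{\e_1/M}|\av H|^2\dd r\le C\int_0^{\e/M}\fint_{\cB_r}|H|^2\dd x\dd r\le Cb_0 .
\]
Since $M=\Lambda b_0$, this means $\Lambda\le16C/\e_1$. Theorem~\ref{th:main} is thus proved for regular solutions.

\subsection{$L^\infty$-estimates for general solutions}

Let $\Psi$ be a matrix-valued test function on $\R^N$ and let $\psi\ge|\Psi|$ be a scalar test function. For regular solutions we have shown that
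\begin{equation}\label{eq:weak}
\int_{\R^N}p(t)\sum_{i,j}\partial_i\partial_j\Psi_{ij}\dd x\le C_*\int_{\R^N}\Big(p(t)\Delta\psi+\frac{2k}t\,\psi\Big)\dd x .
\end{equation}
This inequality is stable under convergence of $p(t)$ in $L^1_{\rm loc}$, so we may use the standard approximation results, cf. \cite{Vaz07}.

First, let the initial datum be bounded. If we mollify it and add a small positive constant, we obtain regular solutions that converge to the given one locally uniformly for $t>0$. Hence Eq.~\eqref{eq:weak} holds for bounded data.

Next, let $n$ be any solution and let $\delta\in(0,T)$. By the existence and uniqueness theory of \cite{BCP84,DK84}, $n(\delta+\cdot)$ is the increasing limit of the solutions with the bounded data $n(\delta)\mathbf 1_{\{|x|<j\}}$. Hence Eq.~\eqref{eq:weak} holds for $t>\delta$ with $2k/(t-\delta)$ in place of $2k/t$, and we let $\delta\to0$.

Taking $\Psi=0$ in Eq.~\eqref{eq:weak} shows that $\mu:=\Delta p(t)+2k/t$ is a non-negative Radon measure. Letting $\psi$ tend uniformly to $|\Psi|$, with supports in a fixed ball, we see that the left-hand side of Eq.~\eqref{eq:weak} is at most $C_*\int|\Psi|\dd\mu$. This is Eq.~\eqref{eq:thm}, and the proof of Theorem~\ref{th:main} is complete.\qed

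\section{$L^1$-type estimate}\label{sec:L1}

The right-hand side of Eq.~\eqref{eq:thm} is linear in $\Delta p$, which is both a divergence in space and a derivative along the flow. Each of these facts gives an $L^1$-estimate.

\subsection{$L^1$-estimates at a fixed time}

\begin{theorem}[Bounded variation of the velocity]\label{th:BV}
Let $n$ be a solution and let $t\in(0,T)$. Then $\nabla p(t)\in BV_{\rm loc}(\R^N)$ and, for any concentric balls $B_R\subset B_{2R}$,
\begin{equation}\label{eq:BV}
|D^2p(t)|(B_R)\le CR^N\Big(\frac1t+\frac1{R^2}\fint_{B_{2R}}p(t)\dd x\Big).
\end{equation}
Moreover, there is a countably $(N-1)$-rectifiable set $\Sigma_t\subset\partial\{p(t)>0\}$, with unit normal $\nu$, and a positive function $V$ on $\Sigma_t$, such that
\begin{equation}\label{eq:SBV}
D^2p(t)=H\,\mathbf 1_{\{p(t)>0\}}\dd x+V\,\nu\otimes\nu\;\mathcal H^{N-1}|_{\Sigma_t}.
\end{equation}
If $p(t)$ has compact support, then
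\begin{equation}\label{eq:total}
|D^2p(t)|(\R^N)\le\frac{2kC_*}{t}\,\big|\{p(t)>0\}\big| .
\end{equation}
\end{theorem}

In Eq.~\eqref{eq:SBV}, $H$ is the classical Hessian. There is no Cantor part, so $\nabla p(t)\in SBV_{\rm loc}$. The second term does not vanish for a travelling wave, and therefore $BV$ cannot be improved to $W^{1,1}$.

\begin{proof}
Eq.~\eqref{eq:BV} follows by testing Eq.~\eqref{eq:thm} with a cut-off function.

Set $u:=\nabla p(t)$, which is smooth in the open set $\{p(t)>0\}$. Let $x$ be a point with $p(t,x)=0$ at which $u$ has an approximate limit or an approximate jump. Then $u(x+\lambda y)$ converges in $L^1(\{|y|<1\})$, as $\lambda\to0$, to a function $u_0(y)$. This function is constant in the first case, and takes values $u^\pm$ on $\{\pm y\cdot\nu>0\}$ in the second. Since $p(t)$ is continuous and vanishes at $x$,
\[
0\le\frac{p(t,x+\lambda y)}{\lambda}=\frac1\lambda\int_0^\lambda y\cdot u(x+\rho y)\dd\rho\longrightarrow y\cdot u_0(y)\qquad\text{in }L^1(\{|y|<1\}).
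\]
In the first case this forces $u_0=0$. In the second case it forces $u^\pm=\pm V^\pm\nu$ with $V^\pm\ge0$.

The absolutely continuous part and the Cantor part of the derivative of a $BV$ function vanish on the set where its approximate limit is zero, and on the set where it has no approximate limit, \cite[Section 3.9]{AFP00}. For $u$, they therefore vanish on $\{p(t)=0\}$. The jump part is $(u^+-u^-)\otimes\nu\,\mathcal H^{N-1}$ restricted to the jump set $\Sigma_t$, which is countably rectifiable. This proves Eq.~\eqref{eq:SBV} with $V=V^++V^-$.

Finally, $D^2p(t)$ is concentrated on $A:=\{p(t)>0\}\cup\Sigma_t$, and $|\Sigma_t|=0$. If $p(t)$ has compact support, then $\Delta p(t)(A)=\Delta p(t)(\R^N)=0$. Evaluating Eq.~\eqref{eq:thm} on $A$ gives Eq.~\eqref{eq:total}.
\end{proof}

\subsection{$L^1$-estimates along trajectories}

Let $0<t_1<t_2<T$. For $n(t_1,x)>0$, we consider the particle trajectory
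\[
\partial_t\Phi_t(x)=-\nabla p\big(t,\Phi_t(x)\big),\qquad\Phi_{t_1}(x)=x .
\]
By conservation of mass, the densities at the two ends of the trajectory determine $\det D\Phi_{t_2}$. The next result shows that they control the whole matrix.

\begin{theorem}[Distortion of the flow]\label{th:flow}
Let $n$ be a bounded solution and let $n(t_1,x)>0$. Then the trajectory exists up to time $t_2$ and stays in $\{n>0\}$. With
\[
\Theta:=\frac{t_2^{2k}\,n(t_2,\Phi_{t_2}(x))}{t_1^{2k}\,n(t_1,x)},
\]
and with $\|\cdot\|$ the operator norm, we have
\[
\int_{t_1}^{t_2}\big|H(t,\Phi_t(x))\big|\dd t\le C_*\log\Theta,\qquad \max\big(\|D\Phi_{t_2}(x)\|,\|D\Phi_{t_2}(x)^{-1}\|\big)\le\Theta^{C_*}.
\]
\end{theorem}

\begin{proof}
As long as the trajectory remains in $\{n>0\}$, Eq.~\eqref{eq:pme} gives
\[
\frac{\mathrm d}{\mathrm dt}\log n(t,\Phi_t)=w(t,\Phi_t).
\]
By the AB-estimate, $t^kn(t,\Phi_t)$ is non-decreasing, so $n$ is bounded away from zero along the trajectory. By (A), the velocity is then bounded, and the trajectory exists up to time $t_2$. The same identity gives $\int_{t_1}^{t_2}(w+2k/t)\dd t=\log\Theta$, and the first inequality follows from Theorem~\ref{th:main}. The second follows from Gronwall's lemma, applied forwards and backwards in time to $\partial_tD\Phi_t=-H\,D\Phi_t$.
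\end{proof}

\section{Conclusions}\label{sec:concl}

Although the pressure of the porous medium equation need not be semiconvex, its Hessian is bounded pointwise by the quantity $\Delta p+2k/t$ of Aronson and B\'enilan. Any bound on this quantity in a Lebesgue space therefore extends to all second derivatives in space, with an arbitrary weight and including the endpoints $L^1$ and $L^\infty$. In particular, the velocity has locally bounded variation at every positive time, including the times at which holes close.

The method has two limitations. The constant $C_*$ is not explicit, because Lemma~\ref{lem:lower} is proved by compactness, and we claim no uniformity in the incompressible limit $\gamma\to\infty$. We have also used the scaling of the power law, and we have not treated the general pressure laws and growth terms considered in \cite{BPS20}.

\end{document}
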